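\documentclass[11pt, reqno]{amsart}
\usepackage[margin=1.12in]{geometry}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\id}{\mathrm{id}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\Ric}{Ric}

\numberwithin{equation}{section}

\begin{document}

\title[Energy-minimizing Identity Maps]{Energy-minimizing Identity Maps of Symmetric Spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{Energy-minimizing maps, $p$-energy, symmetric spaces, spin groups}
\subjclass[2020]{Primary 53C43 Secondary 53C35}

\begin{abstract}
We prove that the identity map of a compact, irreducible symmetric space minimizes energy in its homotopy class if and only if the space is not $2$-connected.  For these spaces, and for the groups $Spin(n)$ with $n \geq 16$, we find all exponents $p$ for which the identity minimizes $p$-energy.  For the simply connected, irreducible symmetric spaces with second homotopy group $\Z/2$, we also compute the infimum of the energy in every homotopy class of self-maps and determine when it is attained.
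\end{abstract}
\maketitle


\section{Introduction}
\label{introduction}

The identity map of a closed Riemannian manifold is always harmonic, but it need not have the least energy in its homotopy class.  For compact symmetric spaces, the infinitesimal form of this question is well understood: Smith \cite{Sm} reduced the stability of the identity to an inequality for the first eigenvalue of the Laplacian, and the spaces which satisfy it are known, see Ohnita \cite{Oh}.  Less is known about the global question.  The identity minimizes energy on Hermitian symmetric spaces, by a theorem of Lichnerowicz \cite{Li}, and on real projective spaces, by a theorem of Croke \cite{Cr}.  It does not on spheres of dimension at least $3$ \cite{ES} or on compact, simply connected Lie groups \cite{Mi}.  To our knowledge, the question has remained open for most other symmetric spaces, including the oriented real Grassmannians of rank at least $3$, the spaces $SU(n)/SO(n)$ and the exceptional Wolf spaces. \\

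The same question can be asked for the $p$-energy $E_{p}(F) = \frac{1}{p}\int |dF|^{p}$, $p \geq 1$, as in the work of Wei \cite{We} and, for spaces of rank $1$, Hoisington \cite{H21}.  There is one general obstruction, due to White:

\begin{theorem}{\em (White \cite{Wh})}
\label{white}
Let $p \geq 1$, and let $F$ be a Lipschitz map between closed, connected Riemannian manifolds.  The infimum of $E_{p}$ in the homotopy class of $F$ depends only on the homotopy class of the restriction of $F$ to the $\lfloor p \rfloor$-skeleton of a triangulation of the domain.  It is zero if and only if this restriction is null-homotopic.
\end{theorem}

Let $k(M)$ be the least $k \geq 1$ with $\pi_{k}(M) \neq 0$.  Theorem \ref{white} shows that the identity map of $M$ cannot minimize $E_{p}$ for $p < k(M)$.  Our first result is that, for the classical energy $E_{2}$ on an irreducible symmetric space, there is no other obstruction.  It holds for every homogeneous Riemannian manifold which is \emph{isotropy irreducible}, meaning that the isometries fixing a point act irreducibly on the tangent space there.

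\begin{theorem}
\label{main}
Let $M$ be a compact, isotropy irreducible Riemannian manifold, for example an irreducible symmetric space of compact type.  The identity map of $M$ minimizes energy in its homotopy class if and only if $\pi_{1}(M) \neq 0$ or $\pi_{2}(M) \neq 0$.  In that case, it minimizes $E_{p}$ if and only if $p \geq k(M)$.
\end{theorem}

Besides the irreducible symmetric spaces, Theorem \ref{main} covers the spaces classified by Wolf \cite{Wo} and Wang and Ziller \cite{WZ}.  Its proof is an averaging argument.  Croke \cite{Cr} bounded the energy of a map of $\R P^{n}$ by averaging over closed geodesics, and the case $k(M) = 1$ is a direct adaptation of his argument.  Hoisington \cite{H23,H24} obtained sharp bounds in terms of area by averaging over totally geodesic surfaces in $\C P^{n}$ and $\R P^{n}$.  We use this technique with surfaces which are not required to be totally geodesic, or even to be known explicitly: we average over the isometric images of a minimizing sequence of spheres. \\

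On a $2$-connected space the relevant exponents are greater than $2$, and this averaging no longer gives a sharp bound.  For the spin groups we replace it with a sharp algebraic inequality for the Cartan $3$-form:

\begin{theorem}
\label{spin}
Let $n \geq 16$, and give $Spin(n)$ a bi-invariant metric.  The identity map of $Spin(n)$ minimizes $E_{p}$ in its homotopy class if and only if $p \geq 3$.  For $p \geq 3$, every minimizer in this class is an isometry.
\end{theorem}

By comparison, the classical argument using the degree of a map applies only when $p$ is at least the dimension, here $n(n-1)/2$.  In the proof of Theorem \ref{spin} we pair a parallel form with its pullback.  This device goes back to Lichnerowicz \cite{Li} and has been developed for manifolds with special holonomy by Hattori \cite{Ha}.  The new ingredient is the pointwise estimate in Proposition \ref{cubic}. \\

Together with a standard second variation computation, Theorem \ref{main} identifies all irreducible symmetric spaces, other than the simply connected groups, for which White's condition on $p$ is sufficient:

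\begin{corollary}
\label{classification}
Let $M$ be an irreducible symmetric space of compact type which is not a simply connected Lie group.  The identity map of $M$ minimizes $E_{p}$ for every $p \geq k(M)$ if and only if $M$ is a sphere or is not $2$-connected.
\end{corollary}

Among the simply connected groups, this property holds for $S^{3}$ and for the groups in Theorem \ref{spin}, and we will see that it fails for $Sp(n)$, $n \geq 2$.  We do not decide it for $SU(n)$ with $n \geq 3$, for $Spin(n)$ with $7 \leq n \leq 15$, or for the five exceptional groups. \\

Our last theorem concerns other homotopy classes.  The simply connected, irreducible symmetric spaces which are neither Hermitian nor $2$-connected are those with $\pi_{2} = \Z/2$.  For these we have:

\begin{theorem}
\label{rigidity}
Let $M$ be a simply connected, irreducible symmetric space of compact type with $\pi_{2}(M) = \Z/2$, of dimension $d$ and maximal sectional curvature $\kappa$.  Let $F$ be a Lipschitz map from $M$ to a Riemannian manifold $N$, and $A^{\star}$ the infimal area of maps $S^{2} \rightarrow N$ freely homotopic to the image under $F$ of the generator of $\pi_{2}(M)$.  Then:
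\begin{equation}
\label{rigidity_eqn}
E_{2}(F) \geq \frac{d \, \kappa \Vol(M)}{8\pi} A^{\star}.
\end{equation}
If equality holds, $F$ is constant or a totally geodesic, homothetic immersion.

If $N = M$, the infimum of the energy in the homotopy class of $F$ is $E_{2}(\id)$ when $F$ acts nontrivially on $\pi_{2}(M)$, and zero otherwise.  It is attained only by isometries and constant maps.
\end{theorem}

In particular, only finitely many homotopy classes of self-maps of such a space contain an energy-minimizing map.

\subsection*{Outline and Notation:} Section \ref{prelims} contains the averaging formula, the facts about symmetric spaces that we need, and the inequality for the Cartan form.  In Section \ref{proofs} we prove the results above and record some consequences.  All manifolds are connected, and all maps are Lipschitz.  The norm $|A|$ of a linear map is its Hilbert-Schmidt norm.  For a map $F$ defined on a closed $d$-manifold $M$, we write:
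\begin{equation*}
e_{p}(F) = \frac{E_{p}(F)}{E_{p}(\id)} = \frac{1}{\Vol(M)} \int_{M} \left( \frac{|dF|^{2}}{d} \right)^{p/2}.
\end{equation*}
By H\"older's inequality, $e_{p}(F)^{1/p}$ is nondecreasing in $p$.  Thus, if the identity minimizes $E_{p}$ for one exponent, it does so for all larger ones.


\section{Preliminary Results}
\label{prelims}

We begin with the averaging formula.  For $p = 2$ and totally geodesic subspaces of $\R P^{n}$, it appears in \cite{Cr} and \cite[Lemma 2.2]{H24}.

\begin{lemma}
\label{averaging}
Let $M$ be a closed Riemannian $d$-manifold and $G$ a compact group of isometries which acts transitively, with irreducible isotropy representation.  Let $d\gamma$ be the Haar probability measure on $G$.  Let $\phi:S \rightarrow M$ and $F:M \rightarrow N$ be maps of Riemannian manifolds, with $S$ closed.  Then for $1 \leq p \leq 2$,
\begin{equation}
\label{averaging_eqn}
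\int_{G} E_{p}(F \circ \gamma \circ \phi) \, d\gamma \leq E_{p}(\phi) \, e_{p}(F),
\end{equation}
with equality if $p = 2$.
\end{lemma}

\begin{proof} Fix a point of $S$ at which $\phi$ is differentiable.  Let $x$ be its image, $K$ the stabilizer of $x$, and $v_{i} \in T_{x}M$ the images under $d\phi$ of an orthonormal basis.  The symmetric tensor $\int_{K} \sum_{i} kv_{i} \otimes kv_{i} \, dk$ is $K$-invariant and has trace $|d\phi|^{2}$.  By irreducibility it is $|d\phi|^{2}/d$ times the identity.  Hence, for every linear map $L$ from $T_{x}M$ to a Euclidean space,
\begin{equation*}
\int_{K} |L \circ k \circ d\phi|^{p} \, dk \leq \left( \int_{K} |L \circ k \circ d\phi|^{2} \, dk \right)^{p/2} = |d\phi|^{p} \left( \frac{|L|^{2}}{d} \right)^{p/2},
\end{equation*}
with equality if $p = 2$.  The point $\gamma x$ is uniformly distributed in $M$, so $F$ is differentiable there for almost every $\gamma$.  Take $L = d(F \circ \gamma)_{x}$, integrate over $G$, and then integrate over $S$. \end{proof}

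In the other direction, the second variation gives a necessary condition for the identity to minimize $E_{p}$.  This is Smith's criterion \cite{Sm} when $p = 2$, and the computation for other $p$ is also well known, cf. \cite{We}.

\begin{lemma}
\label{second_variation}
Let $(M,g)$ be a closed $d$-manifold with $\Ric = \rho g$, and $\lambda_{1}$ the first positive eigenvalue of its Laplacian.  If the identity map minimizes $E_{p}$ in its homotopy class, then $p \geq 2 + d \left( \frac{2\rho}{\lambda_{1}} - 1 \right)$.
\end{lemma}

\begin{proof} For a vector field $X$, the maps $F_{t} = \exp(tX)$ satisfy
\begin{equation*}
|dF_{t}|^{2} = d + 2t \operatorname{div} X + t^{2} \left( |\nabla X|^{2} - \Ric(X,X) \right) + O(t^{3}).
\end{equation*}
The second derivative of $E_{p}(F_{t})$ at $t = 0$ is therefore $d^{p/2-1}$ times the integral of $|\nabla X|^{2} - \Ric(X,X) + \frac{p-2}{d}(\operatorname{div} X)^{2}$.  If $X$ is the gradient of a first eigenfunction of unit $L^{2}$ norm, Bochner's formula shows that this integral is $\lambda_{1}(\lambda_{1} - 2\rho + \frac{p-2}{d}\lambda_{1})$. \end{proof}

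The next two results are used only for Theorem \ref{rigidity}.

\begin{theorem}{\em (See \cite{BRS} and \cite[Chapter 3]{BR})}
\label{helgason}
Let $M$ be a simply connected, irreducible symmetric space of compact type with maximal sectional curvature $\kappa$.  Then $\pi_{2}(M)$ is $\Z$ if $M$ is Hermitian, and $0$ or $\Z/2$ otherwise.  If it is nonzero, it is generated by a totally geodesic, isometric immersion of the $2$-sphere of curvature $\kappa$.
\end{theorem}

\begin{lemma}
\label{spanning}
Let $M = G/K$ be as in Theorem \ref{helgason} and not Hermitian, where $G$ is the identity component of the isometry group.  Let $\mathfrak{g} = \mathfrak{k} + \mathfrak{p}$ be the Cartan decomposition and $\Pi \subseteq \mathfrak{p}$ a plane of curvature $\kappa$.  If a symmetric bilinear form $B$ on $\mathfrak{p}$ has trace zero on $k\Pi$ for every $k \in K$, then $B = 0$.
\end{lemma}

\begin{proof} The group $K$ is connected, and it acts irreducibly on $\mathfrak{p}_{\C}$ because $M$ is not Hermitian.  Extend the metric on $\mathfrak{p}$ to an invariant inner product on $\mathfrak{g}$.  For orthonormal $x,y \in \mathfrak{p}$, let $z = (x + iy)/\sqrt{2}$.  The plane spanned by $x$ and $y$ has curvature $|[x,y]|^{2}$, and in terms of the Hermitian product on $\mathfrak{p}_{\C}$ we have $\langle [x,y], \xi \rangle = i \langle [\xi,z], z \rangle$ for $\xi \in \mathfrak{k}$. \\

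Choose a maximal abelian subalgebra $\mathfrak{t} \subseteq \mathfrak{k}$ containing $[x,y]$, and write $z = \sum z_{\beta}$, where $[\xi,z_{\beta}] = -i \langle \beta,\xi \rangle z_{\beta}$ for $\xi \in \mathfrak{t}$.  Then $[x,y] = \sum |z_{\beta}|^{2} \beta$.  The length of $[x,y]$ is therefore at most that of the highest weight, with equality only if $z$ is an extreme weight vector.  Equality does occur, because a unit vector of nonzero weight is isotropic and so has the form $(x+iy)/\sqrt{2}$ with $x,y$ orthonormal.  It follows that the vector $z$ associated to $\Pi$ is a highest weight vector for some ordering of the roots. \\

The Iwasawa decomposition of the complexification $K_{\C}$ now gives $K_{\C}z \subseteq \C \cdot Kz$.  The hypothesis says that $B(kz,\overline{kz}) = 0$ for $k \in K$, so the function $B(az,\overline{bz})$ on $K_{\C} \times K_{\C}$ vanishes when $a = b$.  It is holomorphic in $a$ and antiholomorphic in $b$, so it vanishes identically.  Since $K_{\C}z$ spans $\mathfrak{p}_{\C}$, we conclude that $B = 0$. \end{proof}

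The rest of this section is devoted to the inequality behind Theorem \ref{spin}.  Give the space of real $n \times n$ matrices the inner product $\langle X,Y \rangle = \tr(XY^{T})$, and let $U_{1},\dots,U_{d}$ be an orthonormal basis of $\mathfrak{so}(n)$, where $d = n(n-1)/2$.  The formula $\omega(X,Y,Z) = \tr(XYZ)$ defines an invariant $3$-form on $\mathfrak{so}(n)$.  For a linear map $A$ of $\mathfrak{so}(n)$ to itself, let
\begin{equation*}
T(A) = \sum_{a,b,c} \omega(AU_{a},AU_{b},AU_{c}) \, \omega(U_{a},U_{b},U_{c}) = 6 \langle A^{*}\omega, \omega \rangle.
\end{equation*}

\begin{proposition}
\label{cubic}
If $n \geq 16$, every linear map $A$ of $\mathfrak{so}(n)$ satisfies:
\begin{equation}
\label{cubic_eqn}
T(A) \leq T(I) \left( \frac{|A|^{2}}{d} \right)^{3/2}.
\end{equation}
Equality holds only if $A = \mu O$, where $\mu \geq 0$ and $O$ is an orthogonal map with $O^{*}\omega = \omega$.
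\end{proposition}

\begin{proof} Let $\theta$ be the maximum of $T$ on the sphere $|A| = 1$.  We will test the Euler-Lagrange equation of a maximizer against one well-chosen linear map, and estimate the result in two ways. \\

\noindent {\em Step 1: Reduction to a positive operator.}  Choose orthonormal bases with $AU_{a} = \sigma_{a}U_{a}'$ and $\sigma_{a} \geq 0$.  The Cauchy-Schwarz inequality gives
\begin{equation}
\label{polar}
T(A) = \sum_{a,b,c} \sigma_{a}\sigma_{b}\sigma_{c} \, \omega(U_{a}',U_{b}',U_{c}') \, \omega(U_{a},U_{b},U_{c}) \leq T(\sqrt{AA^{T}})^{1/2} \, T(\sqrt{A^{T}A})^{1/2}.
\end{equation}
Thus, if $A$ is a maximizer, so is the positive semidefinite map $P = \sqrt{A^{T}A}$.  We will show that $P$ is a multiple of $I$.  This proves (\ref{cubic_eqn}).  It also shows that equality forces $A = \mu O$ with $O$ orthogonal, and for $\mu > 0$ the equation $T(O) = T(I)$ then gives $O^{*}\omega = \omega$. \\

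To each $A$, associate the operator $\Phi_{A}(X) = \sum_{a} (AU_{a})XU_{a}^{T}$ on the space of all $n \times n$ matrices.  It is self-adjoint, because $U_{a}$ and $AU_{a}$ are both skew.  Since $X \mapsto VXW^{T}$ has trace $\tr V \tr W$, we have $\tr(\Phi_{A}\Phi_{B}) = \langle A,B \rangle$ and $\tr(\Phi_{A}^{3}) = T(A)$.  A computation in the standard basis gives
\begin{equation}
\label{identity_operator}
\Phi_{I}(X) = \tfrac{1}{2} \left( (\tr X) I - X^{T} \right),
\end{equation}
so $T(I) = n(n-1)(n-2)/8$.  Hence $\theta \geq c$, where
\begin{equation}
\label{c_eqn}
c = \frac{T(I)}{d^{3/2}}, \qquad c^{2} = \frac{(n-2)^{2}}{8n(n-1)} \geq \frac{49}{480}.
\end{equation}
Write $\Phi = \Phi_{P}$.  Because $P$ is a maximizer,
\begin{equation}
\label{lagrange}
\tr(\Phi^{2}\Phi_{B}) = \theta \langle P,B \rangle \quad \text{for all } B.
\end{equation}

\noindent {\em Step 2: The test map.}  We have $\Phi(X) = \sum_{a} J_{a}XJ_{a}^{T}$, where $J_{a} = \sqrt{P}\,U_{a}$, so $\Phi$ preserves the symmetric matrices and the positive semidefinite ones.  Let $\psi$ maximize $\langle \Phi X,X \rangle$ among symmetric matrices of norm $1$.  Replacing $X = X_{+} - X_{-}$ by $X_{+} + X_{-}$ does not decrease this quantity, so we may take $\psi$ to be positive semidefinite.  Then $\Phi\psi = \lambda\psi$, and $\lambda > 0$ because $\langle \Phi I,I \rangle > 0$.  After conjugating by an element of $O(n)$, we may assume that $\psi$ is diagonal, with entries $\psi_{i} \geq 0$.  Let $y_{i} = \psi_{i}^{2}$, so that $\sum y_{i} = 1$. \\

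Let $e_{jl}$ be the matrix units.  The $(i,k)$ entry of $\Phi e_{jl}$ is
\begin{equation*}
R_{ijkl} = \sum_{a} (J_{a})_{ij}(J_{a})_{kl}.
\end{equation*}
These numbers satisfy $R_{ijkl} = -R_{jikl} = R_{klij}$ and $\sum R_{ijkl}^{2} = 1$.  Let $r_{ij} = R_{ijij}$, so that $r_{ij} = r_{ji}$ and $r_{jj} = 0$.  The diagonal entries of $\Phi\psi = \lambda\psi$ give $\sum_{i} r_{ij}\psi_{i} = \lambda\psi_{j}$.  This implies $y_{j} < 1$ and, by the Cauchy-Schwarz inequality,
\begin{equation}
\label{row}
\sum_{i} r_{ij}^{2} \geq \lambda^{2} \frac{y_{j}}{1-y_{j}}.
\end{equation}
Let $s = \sum_{j} y_{j}^{2}/(1-y_{j})$, and let $q$ be the mean of the four largest $y_{j}$.  From (\ref{row}) we obtain
\begin{equation}
\label{row_sums}
\sum_{i,j} r_{ij}^{2} \geq \lambda^{2}(1+s), \qquad \sum_{i,j} y_{j} r_{ij}^{2} \geq \lambda^{2}s.
\end{equation}
The function $y^{2}/(1-y)$ is strictly convex on $[0,1)$, so
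\begin{equation}
\label{jensen}
s \geq \frac{1}{n-1}, \qquad s \geq \frac{4q^{2}}{1-q},
\end{equation}
and the first of these is an equality only if all $y_{j}$ are equal. \\

We apply (\ref{lagrange}) to $B(X) = \psi X \psi$.  For this map, $\langle P,B \rangle = \sum r_{ij}\psi_{i}\psi_{j} = \lambda$, and (\ref{identity_operator}) gives $\Phi_{B}(X) = \frac{1}{2}(\langle \psi,X \rangle \psi - \psi X^{T}\psi)$.  Therefore
\begin{equation}
\label{tested}
2\theta\lambda = \lambda^{2} - D, \qquad D = \sum_{j,l} \psi_{j}\psi_{l} \langle \Phi e_{jl}, \Phi e_{lj} \rangle = \sum_{i,j,k,l} \psi_{j}\psi_{l} R_{ijkl}R_{ilkj}.
\end{equation}

\noindent {\em Step 3: Two lower bounds for $D$.}  Let $N^{ab} = J_{a}^{T}J_{b}$.  Expanding $D$ and $\lambda^{2} = |\Phi\psi|^{2}$ in terms of the $J_{a}$, we find
\begin{equation*}
D = \sum_{a,b,j,l} \psi_{j}\psi_{l} N^{ab}_{jl}N^{ab}_{lj}, \qquad \lambda^{2} = \sum_{a,b,j,l} \psi_{j}\psi_{l} (N^{ab}_{jl})^{2}.
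\end{equation*}
Thus $\lambda^{2} + D = \frac{1}{2}\sum \psi_{j}\psi_{l}(N^{ab}_{jl} + N^{ab}_{lj})^{2}$.  Keeping only the terms with $j = l$, and using $\sum_{a,b}(N^{ab}_{jj})^{2} = |\Phi e_{jj}|^{2} \geq \sum_{i} r_{ij}^{2}$ and (\ref{row_sums}), we get $\lambda^{2} + D \geq 2\lambda^{2}s$.  By (\ref{tested}),
\begin{equation}
\label{first_bound}
\theta \leq \lambda(1-s).
\end{equation}
In particular, $s < 1$. \\

For the second bound, consider the last sum in (\ref{tested}).  A term vanishes if $i$ or $k$ belongs to $\{j,l\}$.  The terms with $j = l$ or $i = k$ are nonnegative, and those with both $j = l$ and $i = k$ add up to $\sum y_{j}r_{ij}^{2} \geq \lambda^{2}s$.  In the remaining terms, the four indices are distinct. \\

Fix a set of four distinct indices.  Up to sign, $R$ takes three values $u,v,w$ on the $24$ orderings of this set, one for each partition into two pairs, and each is taken $8$ times.  The product $R_{ijkl}R_{ilkj}$ is, up to sign, the product of the values for the two partitions which separate $j$ from $l$.  Each unordered pair $\{j,l\}$ arises from $4$ orderings, and $\psi_{j}\psi_{l} + \psi_{i}\psi_{k} \leq 2q$.  The contribution of these $24$ terms to $D$ is therefore at least
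\begin{equation*}
-8q \left( |uv| + |vw| + |wu| \right) \geq -8q \left( u^{2} + v^{2} + w^{2} \right).
\end{equation*}
Hence $D \geq \lambda^{2}s - qY$, where $Y$ is the sum of $R_{ijkl}^{2}$ over distinct indices.  The entries $R_{ijij}$ and $R_{ijji}$ contribute $2\sum r_{ij}^{2}$ to $\sum R_{ijkl}^{2} = 1$, so (\ref{row_sums}) gives
\begin{equation}
\label{Y_bound}
0 \leq Y \leq 1 - 2\sum_{i,j} r_{ij}^{2} \leq 1 - 2\lambda^{2}(1+s).
\end{equation}
Substituting in (\ref{tested}), we obtain
\begin{equation}
\label{second_bound}
2\theta \leq h(\lambda), \qquad \text{where } h(t) = t(1-s) + q \left( \frac{1}{t} - 2t(1+s) \right).
\end{equation}

\noindent {\em Step 4: Conclusion.}  Since $\theta \geq c$, (\ref{first_bound}) and (\ref{Y_bound}) show that $t_{0} \leq \lambda \leq t_{1}$, where $t_{0} = c/(1-s)$ and $t_{1} = (2+2s)^{-1/2}$.  By (\ref{c_eqn}) and (\ref{jensen}),
\begin{equation*}
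h(t_{1}) = \frac{1-s}{\sqrt{2+2s}} \leq 2c,
\end{equation*}
with equality only if $s = 1/(n-1)$.  We claim that $h(t_{0}) < 2c$, or equivalently that
\begin{equation}
\label{numerical}
q \left( 1 - s - 2c^{2} \frac{1+s}{1-s} \right) < c^{2}.
\end{equation}
To see this, we use the two identities
\begin{equation*}
\frac{1+s}{1-s} - \frac{23+72s}{25} = \frac{2(1-6s)^{2}}{25(1-s)}, \qquad \frac{4q^{2}}{1-q} - \frac{44q-4}{25} = \frac{4(1-6q)^{2}}{25(1-q)}.
\end{equation*}
By the first identity and $c^{2} \geq 49/480$, the expression in parentheses in (\ref{numerical}) is at most $0.8122 - 1.588s$.  By the second identity and (\ref{jensen}), this is at most $1.067 - 2.794q$.  The left side of (\ref{numerical}) is thus at most
\begin{equation*}
\frac{(1.067)^{2}}{4 \cdot 2.794} < 0.102 < \frac{49}{480},
\end{equation*}
which proves the claim. \\

The function $h$ is convex for $t > 0$, and $h(\lambda) \geq 2\theta \geq 2c$ by (\ref{second_bound}).  This is possible only if $\lambda = t_{1}$ and $s = 1/(n-1)$.  All the $\psi_{j}$ are then equal, and equality holds throughout (\ref{Y_bound}), and hence in (\ref{row}).  It follows that the numbers $r_{ij}$, $i \neq j$, are all equal, and that $R$ has no nonzero entries other than $R_{ijij}$ and $R_{ijji}$.  Therefore $P$ is a multiple of $I$. \end{proof}


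\section{Minimizing Properties of the Identity Map}
\label{proofs}

We now prove the results stated in the introduction, in order.

\begin{proof}[Proof of Theorem \ref{main}] Let $k = k(M)$.  If $p < k$, the inclusion of the $\lfloor p \rfloor$-skeleton in $M$ is null-homotopic, so the infimum of $E_{p}$ in the class of the identity is zero by Theorem \ref{white}.  It remains to show that if $k \leq 2$ and $F$ is homotopic to the identity, then $e_{k}(F) \geq 1$. \\

Fix a nontrivial free homotopy class of maps $S^{k} \rightarrow M$, and let $a$ be the infimum of $E_{k}$ in this class.  By Theorem \ref{white}, $a > 0$.  Let $\phi$ belong to the class, and let $\gamma$ be an isometry of $M$.  Then $\gamma^{-1} \circ F \circ \gamma \circ \phi$ is homotopic to $\phi$, so $E_{k}(F \circ \gamma \circ \phi) \geq a$.  Lemma \ref{averaging}, applied to the full isometry group, gives
\begin{equation*}
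a \leq E_{k}(\phi) \, e_{k}(F).
\end{equation*}
Letting $E_{k}(\phi)$ tend to $a$, we conclude that $e_{k}(F) \geq 1$. \end{proof}

\begin{proof}[Proof of Theorem \ref{spin}] Let $M = Spin(n)$.  It is $2$-connected, so the identity does not minimize $E_{p}$ for $p < 3$.  After rescaling, we may assume that the metric is given by the inner product used in Proposition \ref{cubic}.  The form $\omega$ extends to a bi-invariant form on $M$, which is parallel and hence closed and coclosed.  If $F$ is homotopic to the identity, then $\int_{M} F^{*}\omega \wedge *\omega = \int_{M} \omega \wedge *\omega$.  Using left translations to regard each $dF_{x}$ as a linear map of $\mathfrak{so}(n)$, Proposition \ref{cubic} gives
\begin{equation}
\label{calibration}
1 = \frac{1}{\Vol(M)} \int_{M} \frac{T(dF)}{T(I)} \leq e_{3}(F).
\end{equation}
The identity therefore minimizes $E_{p}$ for all $p \geq 3$. \\

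Suppose $F$ also minimizes $E_{p}$ for some $p \geq 3$.  Then $e_{3}(F) = 1$, so almost everywhere $dF = \mu O$ as in Proposition \ref{cubic}, and $F^{*}\omega = \mu^{3}\omega$.  This form is closed in the sense of distributions, so $d(\mu^{3}) \wedge \omega = 0$.  Exterior multiplication by $\omega$ is injective on $1$-forms, because its kernel is a proper invariant subspace of the dual of a simple Lie algebra.  Hence $\mu$ is constant, and $\mu = 1$ by (\ref{calibration}).  Thus $F$ is $1$-Lipschitz.  It is surjective because it has degree $1$, and a surjective $1$-Lipschitz self-map of a compact metric space is an isometry. \end{proof}

\begin{proof}[Proof of Corollary \ref{classification}] If $M$ is not $2$-connected, Theorem \ref{main} applies.  If $M = S^{d}$, the inequality $(|dF|^{2}/d)^{d/2} \geq \det dF$ shows that $e_{d}(F) \geq 1$ for all maps of degree $1$.  By Cartan's classification, the remaining spaces are those in the first four rows of the table below.  The values of $2\rho/\lambda_{1}$ are standard, see the tables in \cite{CH}.  The last column is the lower bound for $p$ in Lemma \ref{second_variation}.

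\begin{equation*}
\renewcommand{\arraystretch}{1.4}
\begin{array}{l|c|c|c|c}
M & d & k(M) & 2\rho/\lambda_{1} & \text{bound for } p \\ \hline
Sp(a+b)/(Sp(a) \times Sp(b)), \ ab \geq 2 & 4ab & 4 & \frac{a+b+1}{a+b} & 2 + \frac{4ab}{a+b} \\
SU(2n)/Sp(n), \ n \geq 3 & (2n+1)(n-1) & 5 & \frac{2n^{2}}{(2n+1)(n-1)} & n+3 \\
F_{4}/Spin(9) & 16 & 8 & \frac{3}{2} & 10 \\
E_{6}/F_{4} & 26 & 9 & \frac{18}{13} & 12 \\
Sp(n), \ n \geq 2 & n(2n+1) & 3 & \frac{2n+2}{2n+1} & n+2
\end{array}
\smallskip
\end{equation*}

In each row the bound is greater than $k(M)$, so the identity does not minimize $E_{k(M)}$.  The last row gives the statement about $Sp(n)$ in the introduction. \end{proof}

\begin{proof}[Proof of Theorem \ref{rigidity}] Let $\phi:S^{2} \rightarrow M$ be the totally geodesic generator in Theorem \ref{helgason}, so that $E_{2}(\phi) = 4\pi/\kappa$, and let $G$ be the identity component of the isometry group of $M$.  For $\gamma \in G$, the map $F \circ \gamma \circ \phi$ is homotopic to $F \circ \phi$.  The energy of a map of a surface is at least its area, so Lemma \ref{averaging} gives
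\begin{equation}
\label{rigidity_pf_eqn}
A^{\star} \leq \int_{G} E_{2}(F \circ \gamma \circ \phi) \, d\gamma = \frac{4\pi}{\kappa} e_{2}(F).
\end{equation}
Since $E_{2}(\id) = \frac{d}{2}\Vol(M)$, this is (\ref{rigidity_eqn}). \\

Suppose equality holds.  Then $F$ minimizes energy in its homotopy class, so it is a Lipschitz, weakly harmonic map and is therefore smooth.  As in the case of $\R P^{n}$ in \cite{H24}, we now use the harmonicity of the restrictions of $F$.  The integrand in (\ref{rigidity_pf_eqn}) is continuous and at least $A^{\star}$, so it equals $A^{\star}$ for every $\gamma$.  Each map $F \circ \gamma \circ \phi$ thus minimizes energy and is harmonic.  Because $\gamma \circ \phi$ is totally geodesic, this says that the second fundamental form $\nabla dF$ has trace zero on every plane tangent to $\gamma \circ \phi$.  Lemma \ref{spanning}, applied to the components of $\nabla dF$, shows that $\nabla dF = 0$.  The pullback of the metric of $N$ is then parallel, and so is a constant multiple of the metric of $M$. \\

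Now let $N = M$.  The $2$-skeleton of $M$ is simply connected, and so is homotopy equivalent to a wedge of $2$-spheres.  The restriction of $F$ to it is therefore determined up to homotopy by the action of $F$ on $\pi_{2}(M)$.  If this action is zero, the infimum of the energy is zero by Theorem \ref{white}, and only constant maps attain it.  Otherwise the action is the identity, and Theorems \ref{white} and \ref{main} show that the infimum is $E_{2}(\id)$. \\

In the second case, we claim that $A^{\star} = 4\pi/\kappa$.  By a theorem of Sacks and Uhlenbeck \cite{SU}, the second homotopy group of a closed, simply connected Riemannian manifold is generated by classes containing conformal branched immersions of least area.  The nonzero class in $\pi_{2}(M)$ therefore contains one.  Its induced metric has curvature at most $\kappa$ by the Gauss equation, and total curvature at least $4\pi$ by the Gauss-Bonnet formula with branch points.  Its area is thus at least $4\pi/\kappa$, which is the area of $\phi$.  This proves the claim.  A map in the class of $F$ with energy $E_{2}(\id)$ consequently gives equality in (\ref{rigidity_eqn}).  It is a homothetic immersion with factor $1$, and since $M$ is compact and simply connected, it is an isometry. \end{proof}

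Some restriction on $n$ is needed in Proposition \ref{cubic}.  The orthogonal projection $A$ onto one of the simple ideals of $\mathfrak{so}(4) \subseteq \mathfrak{so}(n)$ has $T(A)^{2} = |A|^{6}/12$, which violates (\ref{cubic_eqn}) for $4 \leq n \leq 8$.  We do not know whether (\ref{cubic_eqn}) holds for $9 \leq n \leq 15$. \\

An isotropy irreducible space is Einstein, so Theorem \ref{main} and Lemma \ref{second_variation} show that $\lambda_{1} \geq 2\rho$ on every compact, isotropy irreducible space which is not $2$-connected.  This proof uses no classification and no computation of eigenvalues. \\

Finally, Theorem \ref{main} determines the infimum of the energy in the class of the identity for every compact, simply connected symmetric space, irreducible or not:

\begin{proposition}
\label{products}
Let $M = M_{1} \times \dots \times M_{r}$ be a Riemannian product of compact, isotropy irreducible spaces, and $d'$ the sum of the dimensions of the factors which are not $2$-connected.  Then the infimum of the energy in the homotopy class of the identity is $\frac{d'}{2}\Vol(M)$.
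\end{proposition}

\begin{proof} Let $F$ be homotopic to the identity.  Restricting $F$ to a slice parallel to $M_{i}$ and projecting to $M_{i}$ gives a map homotopic to the identity of $M_{i}$.  The differentials of these maps are the diagonal blocks of $dF$, so Theorem \ref{main} and Fubini's theorem give $E_{2}(F) \geq \frac{d'}{2}\Vol(M)$.  For the reverse inequality, take the product of the identity maps of the factors which are not $2$-connected with self-maps of the other factors which are homotopic to the identity and have arbitrarily small energy.  Such maps exist by Theorem \ref{white}. \end{proof}


\end{document}
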